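\documentclass[onecolumn,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Nonconservation of energy for weak solutions of the 2D Euler equations\\ with vortex sheet data of distinguished sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that weak solutions of the two-dimensional Euler equations in Delort's class need not conserve energy. We construct a nonnegative initial vorticity of locally finite kinetic energy, a singular measure on a line segment, with the following property. Every small Lipschitz function of time that vanishes at time zero is the change of kinetic energy of a global, unforced weak solution with this initial vorticity. The vorticity stays nonnegative and is carried by a rectifiable curve at all times.
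\end{abstract}

\maketitle

\section{\label{sec:intro}Introduction}

The Euler-$\alpha$ model \cite{HMR} regularizes the Euler equations while keeping their Hamiltonian structure. In two dimensions it has a unique global solution whenever the initial vorticity is a finite measure \cite{OS}. Bardos, Linshiz and Titi proved that a smooth self-avoiding vortex sheet stays smooth under this model \cite{BLT1}. They also proved that, for vorticity of one sign, a subsequence of the solutions converges to a weak solution of the Euler equations as $\alpha\to0$ \cite{BLT2}. One would like to know which properties of the regularized dynamics are shared by the class of solutions in which these limits lie. This paper concerns the most basic one, conservation of energy.

The class in question is that of Delort \cite{D}: the velocity is locally square integrable and the vorticity is a nonnegative measure. Following DiPerna and Majda \cite{DM}, such initial data are called vortex sheet data. Delort proved global existence, and his solutions were later recovered by vanishing viscosity and by vortex methods \cite{M,S1,S2}. Existence without the sign condition has recently been announced in \cite{Li}. Recent preprints establish non-uniqueness for unbounded vorticity \cite{Choi,HQSZ,Co}, and in \cite{Co} the vorticity is nonnegative.

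Less is known about the energy. It is conserved by every weak solution whose vorticity is bounded in $L^{3/2}$ \cite{CLNS}. For vortex sheet data of one sign the viscous dissipation vanishes in the inviscid limit \cite{DP}, but this does not give conservation for the weak limit. In the other direction, convex integration produces dissipative solutions from vortex sheets \cite{Sz,MS}, with no bound on the vorticity as a measure. It also produces nonconservative solutions with vorticity of both signs in $L^p$, for $p$ slightly larger than one \cite{BCK}. These methods approximate a non-solution weakly by solutions. This cannot be done with nonnegative vorticity, since by Delort's argument weak limits of such solutions are again solutions. Bursts and collapses of point vortices also change the energy \cite{GP}, but they need both signs, and their kinetic energy is locally infinite. To our knowledge it has remained open whether a weak solution with nonnegative vorticity must conserve energy.

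We show that it need not, and that the energy can even be prescribed as a function of time. The vorticity consists of three clusters, each of which consists of three smaller clusters, and so on without end. Each cluster is kept near a resonance of the three-vortex problem by the quadrupole fields of its own constituents, and energy is passed along this hierarchy to or from infinitely small scales. Several ingredients are borrowed. Arrays of vortices appear in the non-uniqueness result \cite{HQSZ}. Steering large scales by averaged small scales is the principle of \cite{AS}. We also use the pendulum approximation near a resonance \cite{AKN}, controllability by recurrence \cite{Lo}, and sliding-mode feedback \cite{U}. What we need of these is proved below.

The main result is Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:weak} recalls the weak vorticity formulation. Section~\ref{sec:triple} studies the resonant motion of three vortices, which is the building block of the construction.

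\section{\label{sec:weak}Weak vorticity formulation and energy}

We identify $\mathbb{R}^2$ with $\mathbb{C}$ and write the vorticity as $\curl u=2\pi\mu$. The Euler equations then read
\begin{equation}\label{eq:euler}
\partial_t\mu+\operatorname{div}(u\mu)=0,\qquad
u(z,t)=i\int\frac{d\mu_t(z')}{\overline{z-z'}} .
\end{equation}
A \emph{weak solution} is a field $u\in L^\infty_{loc}([0,\infty);L^2_{loc})$ of this form such that
\begin{equation}\label{eq:weak}
\int\big(u(t)-u(0)\big)\cdot\nabla^\perp\varphi\,dx=\int_0^t\!\!\int u\otimes u:\nabla\nabla^\perp\varphi\,dx\,dt'
\end{equation}
for all $\varphi\in C_c^\infty(\mathbb{R}^2)$ and $t>0$.

\begin{theorem}\emph{(Delort \cite{D})}
If $\mu_0\ge0$ is a compactly supported measure in $H^{-1}(\mathbb{R}^2)$, then there is a global weak solution with initial value $\mu_0$ and with $\mu_t\ge0$.
\end{theorem}

Since the total circulation is not zero, the kinetic energy diverges logarithmically at infinity. Its finite part is $2\pi E(\mu)$, where
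\[
E(\mu)=-\frac12\iint\log|z-z'|\,d\mu(z)\,d\mu(z').
\]
We use the following form of the symmetrization of Delort and Schochet \cite{D,S1}. The kernel
\[
\mathcal{H}_\varphi(z,z')=\frac{(\nabla\varphi(z)-\nabla\varphi(z'))\cdot(z-z')^\perp}{2|z-z'|^2}
\]
is bounded, and it is continuous off the diagonal.

\begin{proposition}\label{prop:weak}
Let $\mu_t$, $t\ge0$, be a weakly continuous family of probability measures, supported in a fixed disc and with center of mass $0$. Suppose that $\mu_t(B(z,r))\le Cr^\lambda$ for some $\lambda>0$ and all $z,r,t$. Then $u\in C([0,\infty);L^2_{loc})$, and
\begin{equation}\label{eq:kinetic}
\frac12\int\big(|u(t)|^2-|u(0)|^2\big)dx=2\pi\big(E(\mu_t)-E(\mu_0)\big).
\end{equation}
Moreover, $u$ is a weak solution if
\begin{equation}\label{eq:schochet}
\int\varphi\,d\mu_t-\int\varphi\,d\mu_0=\int_0^t\!\!\iint\mathcal{H}_\varphi\,d\mu_{t'}\,d\mu_{t'}\,dt'
\end{equation}
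for all $\varphi\in C_c^\infty(\mathbb{R}^2)$ and $t>0$.
\end{proposition}

\begin{proof}
We have $\int\mu_t(B(z,r))^pdz\le Cr^{2+\lambda(p-1)}$. Summing over dyadic $r$ bounds $u(t)$ in $L^p_{loc}$ for some $p>2$, uniformly in $t$. Weak continuity of $\mu_t$ gives continuity of $u$ in $L^1_{loc}$, hence in $L^2_{loc}$.

For a smooth probability density $\mu$ with compact support, integration by parts gives
\[
\frac12\int_{|x|<R}|u|^2=\pi\log R+2\pi E(\mu)+O(R^{-1}),\qquad
\int u\otimes u:\nabla\nabla^\perp\varphi=-2\pi\iint\mathcal{H}_\varphi\,d\mu\,d\mu .
\]
Both identities extend to $\mu_t$ by mollification, because its logarithmic potential is continuous and $\mu_t\otimes\mu_t$ does not charge the diagonal. The first gives \eqref{eq:kinetic}. The integral there converges absolutely, since $u(t)-u(0)=O(|x|^{-3})$. The second turns \eqref{eq:schochet} into \eqref{eq:weak}.
\end{proof}

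\section{\label{sec:triple}Resonant motion of three point vortices}

Consider three vortices with strengths $a_1,a_2,a_3>0$, $\sum a_j=1$, and distinct positions $w=(w_1,w_2,w_3)$ satisfying $\sum a_jw_j=0$. For a real function $V$ of $w$ we put $(X_V)_j=-2ia_j^{-1}\partial V/\partial\bar w_j$. Then $dV(X_{V'})=-dV'(X_V)$. The three-vortex system is
\begin{equation}\label{eq:three}
\frac{dw}{ds}=X_H(w),\qquad H=-\sum_{j<k}a_ja_k\log|w_j-w_k| .
\end{equation}
We define
\[
L=\sum_ja_j|w_j|^2,\qquad Q=\sum_ja_jw_j^2,\qquad
\cT_j=\sum_{k\ne j}\frac{a_k}{(w_j-w_k)^2},\qquad
Y=H+\frac\sigma2\log L,
\]
where $\sigma=\sum_{j<k}a_ja_k$. Here $Q$ is the quadrupole moment of the triple, and $\cT_j$ describes the strain exerted at $w_j$ by the other two vortices. The functions $H$, $L$ and $Y$ are conserved, and $Y$ is invariant under dilations. We write
\[
\dot\cT_j=d\cT_j(X_H),\qquad D_j=d|\cT_j|(X_H)
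\]
for derivatives along \eqref{eq:three}.

Vortices of one sign turn around each other, and $Q$ usually averages to zero. At a resonance this can fail.

\begin{proposition}\label{prop:triple}
There are strengths $a_j$, numbers $Y_*$ and $Y_0,q>0$, and a smooth family of configurations $v(Y,\psi)$, defined for $|Y-Y_*|<2Y_0$ and $\psi\in\mathbb{R}/2\pi\mathbb{Z}$, with the following properties.
\begin{enumerate}
\item[(i)] The formula $w=\sqrt L\,e^{i\theta}v(Y,\psi)$ defines coordinates $(L,Y,\psi,\theta)$ on an open set of configurations. In these coordinates \eqref{eq:three} becomes
\[
\frac{dL}{ds}=\frac{dY}{ds}=0,\qquad \frac{d\psi}{ds}=\frac{2\pi}{P(Y)L},\qquad 2\frac{d\theta}{ds}=\frac{\nu(Y)}{L},
\]
where $P>0$ and $\nu$ are smooth, $\nu(Y_*)=0$, and $\nu'$ does not vanish.
\item[(ii)] The configuration $w^*=v(Y_*,0)$ is real, and the mean of $Q(v(Y_*,\psi))$ over $\psi$ equals $-q$.
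\item[(iii)] None of the $\cT_j$ vanishes on this open set, and $D_3(v(Y_*,\cdot))\not\equiv0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $a_1=a_2=\eta$ and $a_3=1-2\eta$, with $\eta$ small. Put $x=w_1-w_3$, $y=w_2-w_3$ and $\zeta=x/y$. For $0<|\zeta|<1$ the system reads
\begin{equation}\label{eq:xy}
\bar x\frac{dx}{ds}=i(1+\eta\bar U_1),\qquad \bar y\frac{dy}{ds}=i(1+\eta\bar U_2),
\end{equation}
where
\[
U_1=\frac{x}{x-y}+\frac xy-1=-1-\sum_{k\ge2}\zeta^k,\qquad
U_2=\frac{y}{y-x}+\frac yx-1=\zeta^{-1}+\sum_{k\ge1}\zeta^k .
\]
Also
\[
Q=\eta(x^2+y^2)-\eta^2(x+y)^2,\qquad L=\eta(|x|^2+|y|^2)-\eta^2|x+y|^2 .
\]

Start from $x=r$, $y=1$, with $r$ near $2^{-1/2}$. For $\eta=0$ the solution of \eqref{eq:xy} is $x=re^{is/r^2}$, $y=e^{is}$. Hence, for small $\eta$, $\arg\zeta$ increases at a positive rate and reaches $\pi$ at a time $P/2$ which is smooth in $(r,\eta)$. Let $\beta=2\arg y(P/2)$, with the continuous branch of the argument. The configuration is collinear at the times $0$ and $P/2$. Reflection in a line reverses time, so
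\[
w(-s)=\overline{w(s)},\qquad w(s+P)=e^{i\beta}w(s).
\]
For $\eta=0$ we have $\beta=2\pi/(r^{-2}-1)$. By the implicit function theorem there is $r(\eta)=2^{-1/2}+O(\eta)$ at which $\beta=2\pi$ and $\partial_r\beta\ne0$. The corresponding solution is periodic. Moreover, as $\eta\to0$,
\[
\eta^{-1}\partial_rY\to-\frac1r+\frac{2r}{1+r^2}\ne0,
\]
so $Y$ can replace $r$ as the parameter.

Let $\langle\cdot\rangle$ denote the time average on the periodic solution. By \eqref{eq:xy},
\[
\frac{d}{ds}(x^3\bar x)=ix^2\big(2+\eta(3\bar U_1-U_1)\big).
\]
Thus $\langle x^2\rangle=\frac\eta2\langle x^2(U_1-3\bar U_1)\rangle$, and the same holds for $y$ with $U_2$. For $\eta=0$ we have $x^2=\frac12e^{4is}$, $y^2=e^{2is}$ and $\zeta=2^{-1/2}e^{is}$, which gives
\[
\langle x^2U_1\rangle=\langle y^2U_2\rangle=\langle(x+y)^2\rangle=0,\qquad
\langle x^2\bar U_1\rangle=-\tfrac18,\qquad \langle y^2\bar U_2\rangle=\tfrac12 .
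\]
Therefore $\langle Q\rangle=-\frac9{16}\eta^2+O(\eta^3)$. This average is real, because $w(-s)=\overline{w(s)}$, and so it is negative for small $\eta$.

As $\eta\to0$, on the periodic solution,
\[
\cT_1\to x^{-2},\qquad \cT_2\to y^{-2},\qquad \eta^{-1}|\cT_3|\to|2e^{-4is}+e^{-2is}| .
\]
The last function is positive and not constant. This gives (iii) near the periodic solution.

Fix such an $\eta<1/3$, and let $Y_*$ be the value of $Y$ on the periodic solution. Use the symmetry $w(s)\mapsto\rho w(s/\rho^2)$ to normalize each solution of the family to $L=1$. Call it $w^Y$, and let $P(Y)$, $\beta(Y)$ be its period and angle. Set
\[
v(Y,\psi)=e^{-i\psi(\beta-2\pi)/2\pi}\,w^Y\!\Big(\frac{P\psi}{2\pi}\Big),\qquad \nu=\frac{2(\beta-2\pi)}{P}.
\]
Then $v$ is $2\pi$-periodic in $\psi$. A configuration $\sqrt L\,e^{i\theta}v(Y,\psi)$ determines $L$ and $Y$, then $\psi$ through $\arg\zeta$, and then $\theta$, all smoothly. The remaining assertions follow on taking $Y_0$ small.
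\end{proof}

A resonant triple thus carries a mean quadrupole, whose direction is given by $2\theta$. In a weak external strain this direction will swing like a pendulum. We shall need to move the pendulum between its two equilibria with a torque much weaker than the restoring force.

\begin{lemma}\label{lem:pend}
Let $G,\delta>0$, and let $\mathcal{A}\subset\mathbb{R}/2\pi\mathbb{Z}$ be finite. There is a finite collection of $C^{1,1}$ paths, each defined on a compact interval, with the following property. For every $g\in[-G,G]$ and $\chi_0,\chi_1\in\mathcal{A}$, some path $\gamma$ in the collection goes from $\chi_0$ to $\chi_1$, has $\gamma'=0$ at both ends, and satisfies
\[
\|\gamma''+g\sin\gamma\|_{L^\infty}<\delta .
\]
\end{lemma}

\begin{proof}
Fix $g$, and call two angles equivalent if such a path joins them. Time reversal and concatenation show that this relation is symmetric and transitive. The solution of $\gamma''+g\sin\gamma=0$ that starts at rest at $\chi_0$ is periodic or constant, so it is again at rest at $\chi_0$ at some later time. Add to it $\chi_1-\chi_0$ times a smooth function that goes from $0$ to $1$ with zero derivative at both ends. This joins $\chi_0$ to every nearby $\chi_1$. The equivalence classes are therefore open, and there is only one. A path that works for $g$ also works for nearby values, so finitely many paths suffice.
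\end{proof}

\section{\label{sec:main}Weak solutions with prescribed energy}

We now state the main result.

\begin{theorem}\label{thm:main}
There are a probability measure $\mu_0\in H^{-1}(\mathbb{R}^2)$, supported in a segment of the real axis, and a constant $c_0>0$ with the following property. Let $f:[0,\infty)\to\mathbb{R}$ be Lipschitz, with $f(0)=0$, $|f|\le c_0$ and $|f'|\le c_0$. Then the Euler equations \eqref{eq:euler} have a weak solution $u\in C([0,\infty);L^2_{loc})$ with initial value $\mu_0$ such that, for all $t\ge0$,
\[
\frac12\int_{\mathbb{R}^2}\big(|u(x,t)|^2-|u(x,0)|^2\big)\,dx=f(t).
\]
For every $t$, $\mu_t$ is a probability measure without atoms, supported on a rectifiable curve in a fixed disc.
\end{theorem}

In particular, the same initial vorticity gives rise to solutions whose energy is strictly decreasing, constant, or strictly increasing. By the scaling $u\mapsto\Lambda u(x/\rho,\Lambda t/\rho)$, the constant $c_0$ can be made as large as we wish at the cost of rescaling $\mu_0$. We remark that $\mu_0$ is a self-similar Cantor measure, so it is singular with respect to arc length.

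We outline the proof. We first cut off the hierarchy of clusters at a finite depth $N$ and apply a force to the last generation only. The force is chosen by a feedback rule. Under this rule every cluster turns its mean quadrupole with or against the ambient strain, as its parent requires, and the parent uses these quadrupoles to stay in resonance. Each generation also adjusts its size so as to correct the error in the energy left by the earlier generations. The resulting bounds are independent of $N$. As $N\to\infty$ the force disappears from the weak formulation, while the work it does remains.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix the triple of Proposition~\ref{prop:triple}. Put $A=\sum a_j^2<1$, and let $\cS$ be the compact set of configurations given by $|\log L|\le1$ and $|Y-Y_*|\le Y_0$ in the coordinates of that proposition.

We use two small parameters. First we choose $\delta$, with $1/\delta$ an integer. Then we choose $\eps$, small in terms of $\delta$, with $\delta^4/\eps$ an integer. The constants $C$, $\kappa>0$ and those in $O(\cdot)$ depend only on the triple. Those in $O_\delta(\cdot)$ may also depend on $\delta$. No constant depends on $N$, on $f$, or on the cluster considered. We take $\eps$ so small that each of the terms $O_\delta(\eps^{1/4})$ below is less than $\delta^2$. Finally, let $c_0=\min(\sigma A/8,\eps)$ and $F=f/2\pi$.

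\bigskip\noindent\textit{Step 1.} We define the approximate solutions. For a word $I=j_1\dots j_n$ of length $|I|=n\ge0$ in the letters $1,2,3$, let
\[
m_I=a_{j_1}\cdots a_{j_n},\qquad \ell_I=(m_I\eps^n)^{1/2}.
\]
Note that $\sum_{|I|=n}m_I^2=A^n$. Fix $N\ge2$, and consider point vortices of strengths $m_J$ at positions $z_J$, $|J|=N$. The \emph{cluster} $I$ consists of the vortices whose words begin with $I$. It has strength $m_I$, and we denote its center of mass by $z_I$. For $|I|<N$ its \emph{shape} is
\[
w_I=\ell_I^{-1}(z_{I1}-z_I,\;z_{I2}-z_I,\;z_{I3}-z_I).
\]
Its natural time variable is $s=t/\eps^{|I|}$. We call a configuration \emph{admissible} if $w_I\in\cS$ for all $|I|<N$. For small $\eps$ this implies:
\begin{equation}\label{eq:geom}
\begin{gathered}
\text{the cluster $I$ lies within distance $C\ell_I$ of $z_I$,}\\
\text{and the clusters $Ij$ and $Ik$, $j\ne k$, are at distance at least $\kappa\ell_I$.}
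\end{gathered}
\end{equation}

At $t=0$ we take $z_\emptyset=0$ and $w_I=w^*$ for all $I$. The centers $z_I(0)$ are then real and do not depend on $N$ or $f$. The vortices move according to
\begin{equation}\label{eq:ode}
\frac{dz_J}{dt}=i\sum_{J'\ne J}\frac{m_{J'}}{\overline{z_J-z_{J'}}}+f_J ,
\end{equation}
where, for $|I|=N-1$,
\[
f_{Ij}=\eps^{2-N}\ell_I\,(X_{B_I})_j(w_I),\qquad B_I(w)=\frac q2\sum_ka_k^2\,c_{Ik}(t)\,|\cT_k(w)| .
\]
The $c_{Ik}(t)=\pm1$ are piecewise constant \emph{commands}, to be chosen in Step 3. The function $B_I$ is invariant under translations and rotations. Hence the force changes neither the center of mass nor the moment of inertia of any cluster $K$ with $|K|<N$.

\bigskip\noindent\textit{Step 2.} We derive the equations for a cluster. For $|I|<N$ let
\[
L_I=L(w_I),\quad Q_I=Q(w_I),\qu\ T_{Ij}=\cT_j(w_I),\quad
M_I=\frac1{m_I\ell_I^2}\sum_{J\text{ in }I}m_J|z_J-z_I|^2 .
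\]
Put $T_\emptyset=0$. For $|J|=N$ we \emph{define} $L_J=1$ and $Q_J=q\,c_J\bar T_J/|T_J|$. We also introduce the energy of the $n$-th generation,
\[
E_n=-\frac12\sum_{\substack{|I|=|I'|=n\\ I\ne I'}}m_Im_{I'}\log|z_I-z_{I'}|,\qquad E_0=0 .
\]

\begin{proposition}\label{prop:eqs}
Suppose the configuration is admissible, let $|I|=n<N$, and let $s=t/\eps^n$. Then $M_I=L_I+O(\eps)$, $dT_I/ds=O(\eps)$, and
\begin{gather}
\frac{dw_I}{ds}=X_{H+\eps V_I}(w_I)+O(\eps^{3/2}),\qquad
V_I(w)=\frac12\re\Big(T_IQ(w)+\sum_ja_j^2Q_{Ij}\cT_j(w)\Big),\label{eq:shape}\\
\frac{dM_I}{ds}=-2\eps\im(T_IQ_I)+O(\eps^{3/2}),\label{eq:M}\\
E_{n+1}-E_n=\sum_{|K|=n}m_K^2\big(H(w_K)-\sigma\log\ell_K\big)+O(\eps A^n).\label{eq:En}
\end{gather}
In \eqref{eq:shape}, $T_I$ and $Q_{Ij}$ are treated as time-dependent coefficients. If $n\ge1$, then also
\begin{equation}\label{eq:dEn}
\Big|\frac{dz_I}{dt}\Big|\le C(m_I\eps^{1-n})^{1/2},\qquad
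\Big|\frac{dE_n}{dt}\Big|\le C\eps^{2-n}A^n .
\end{equation}
\end{proposition}

\begin{proof}
The velocity of a center of mass is the average over the cluster of the field induced from outside it. For a cluster of one vortex the force $f_J$ must be added.

Measure lengths in units of $\ell_I$ and time in units of $\eps^n$, and suppose first that $n<N-1$. The displacements $\xi$ of the vortices of the cluster $Ij$ from its center are $O(\sqrt\eps)$. They have mean zero, and the mean of $\xi^2$ is $a_j\eps(Q_{Ij}+O(\eps))$. By Taylor's formula, the cluster $Ik$ gives the cluster $Ij$ the mean velocity
\[
ia_k\overline{\big(\Delta^{-1}+\eps(a_jQ_{Ij}+a_kQ_{Ik})\Delta^{-3}\big)}+O(\eps^{3/2}),\qquad \Delta=(w_I)_j-(w_I)_k .
\]
Summed over $k\ne j$, this is the field generated by $H$ and by $\eps$ times the second part of $V_I$. For $n=N-1$ the latter field is exactly the force $f_{Ij}$, by the definition of $Q_J$.

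Next consider the vortices outside $I$. Let $K$ be an ancestor of $I$ with $|K|=k<n$. By \eqref{eq:geom}, the vortices whose last common ancestor with $I$ is $K$ induce on $I$ a velocity gradient of size at most $Cm_K/\ell_K^2=C\eps^{-k}$, in the original units. The two siblings of $I$ dominate, and they can be replaced by point vortices with a relative error $O(\sqrt\eps)$. Hence, in the units of $I$, the external velocity at displacement $\xi$ from $z_I$ is
\[
\text{const}-i\eps\overline{T_I\xi}+O(\eps^{3/2}).
\]
This gives the first part of $V_I$, and \eqref{eq:shape} follows. It also gives \eqref{eq:M}, because the internal interactions and the force conserve $M_I$. The relation $M_I=L_I+O(\eps)$ follows from \eqref{eq:geom}. The bound on $dT_I/ds$ follows from \eqref{eq:shape} for the parent of $I$, whose time unit is $1/\eps$ times longer.

In $E_{n+1}$, the pairs with a common parent give the sum in \eqref{eq:En}. The other pairs give $E_n$. The first-order terms in their Taylor expansion vanish, so the error is at most
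\[
C\sum_{|I|=n}m_I\ell_I^2\sum_{I'\ne I}\frac{m_{I'}}{|z_I-z_{I'}|^2}\le C\eps^{1-n}\sum_{|I|=n}m_I\ell_I^2=C\eps A^n .
\]

Finally, let $v_I$ be the velocity of $z_I$ in the free point vortex system formed by the centers of the $n$-th generation. Summing over the ancestors $K$ of $I$, and expanding as before, we find
\[
|v_I|\le C\sum_K\frac{m_K}{\ell_K}\le C(m_I\eps^{1-n})^{1/2},\qquad
\Big|\frac{dz_I}{dt}-v_I\Big|\le C\sum_K\frac{m_K}{\ell_K}\eps^{n-|K|}\le C\eps(m_I\eps^{1-n})^{1/2}.
\]
The gradient of $E_n$ with respect to $z_I$ is orthogonal to $v_I$ and has length $m_I|v_I|$. This gives \eqref{eq:dEn}.
\end{proof}

\bigskip\noindent\textit{Step 3.} We choose the commands. Let $(L_I,Y_I,\psi_I,\theta_I)$ be the coordinates of $w_I$. For $|I|<N$ define
\[
h_I=\frac\sigma2\log M_I,\qquad \tilde H_I=H(w_I)+\frac\eps2\re(T_IQ_I),\qquad
p_I=\frac{\nu(\tilde H_I+h_I)}{\sqrt\eps\,M_I}.
\]
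Note that $\tilde H_I+h_I=Y_I+O(\eps)$. For $1\le|I|<N$ we have $\kappa\le|T_I|\le C$, and we put
\[
\chi_I=2\theta_I+\arg T_I+\pi,\qquad g_I=\sigma q\,\nu'(Y_*)\frac{|T_I|}{L_I}.
\]
We follow $\chi_I$ continuously from its initial value, which is $\pi$ because $T_I(0)>0$. The $g_I$ are bounded by a constant $G$ that depends only on the triple. We fix the paths of Lemma~\ref{lem:pend} for $G$, $\delta$ and $\mathcal{A}=\{\pi,\pm\delta,\pi\pm\delta\}$. The normalized error in the energy of the $n$-th generation is
\[
d_n(t)=A^{-n}\big(E_n(t)-E_n(0)-F(t)\big).
\]

For each cluster $I$ we divide its $s$-axis, starting from $0$, into \emph{slots} of length $\tau=\delta^2$, and also into \emph{windows} of length $\Theta=\delta^{-2}$. Each window of $I$ is a union of slots of $I$. Each slot of the parent of $I$ has length $\tau/\eps$ in the time of $I$, and is a union of windows of $I$. A prime on $\gamma_I$ below denotes the derivative with respect to the slow time $\sqrt\eps\,s$. We set $\sgn0=1$. The following rules are applied, parents before children.

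\begin{enumerate}
\item[(R1)] Let $1\le|I|=n<N$. At the start of each slot of its parent, $I$ receives a command $c_I=\pm1$. Put $b_I=\sgn(h_I-d_n)$, and define $\chi_I^*\in\mathcal{A}$ by
\[
e^{i\chi_I^*}=c_I\cos\delta+ib_I\sin\delta .
\]
A reference angle $\gamma_I$, initially at rest at $\pi$, moves in slow time from its previous resting value to $\chi_I^*$. It follows the path given by Lemma~\ref{lem:pend} for the current value of $g_I$, and then stays at rest until the end of the slot. The transition takes a fraction $O_\delta(\sqrt\eps)$ of the slot.
\item[(R2)] Let $|I|<N$. At the start of each window of $I$, put $\varsigma_I=-\sgn\nu'(Y_*)\,\sgn Z_I$, where
\[
Z_I=(p_I-\gamma_I')+(\chi_I-\gamma_I)\quad(I\ne\emptyset),\qquad Z_\emptyset=p_\emptyset .
\]
\item[(R3)] Let $|I|<N$. At the start of each slot of $I$, put $c_{Ij}=-\varsigma_I\sgn D_j(w_I)$ for $j=1,2,3$.
\end{enumerate}

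Each of these signs is kept until it is next updated. For fixed $N$ there are finitely many updates in any bounded time interval. So the rules and \eqref{eq:ode} determine a solution for as long as it is admissible.

\bigskip\noindent\textit{Step 4.} We prove bounds that are uniform in $N$.

\begin{proposition}\label{prop:bounds}
If $\delta$ is small, and $\eps$ is small in terms of $\delta$, then the solution is admissible for all $t\ge0$, and $|d_n(t)|\le1$ for $1\le n<N$.
\end{proposition}

\begin{proof}
Let $[0,t_1]$ be an interval on which the solution is admissible, $|p_\emptyset|\le\eps^{1/4}$, and
\begin{equation}\label{eq:boot}
|\chi_I-\gamma_I|\le\eps^{1/4},\qquad |p_I-\gamma_I'|\le\eps^{1/4},\qquad |h_I-d_n|\le\delta
\qquad(1\le|I|=n<N).
\end{equation}
At $t=0$ we have $\chi_I=\gamma_I$, $\gamma_I'=d_n=0$, $p_I=O(\sqrt\eps)$ and $h_I=O(\eps)$, so these conditions hold strictly. We show that they hold strictly on all of $[0,t_1]$. By continuity they then hold for all time.

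We shall twice use the following fact. If the increment of a sequence at each step has sign opposite to that of the current term, and size at most $b$, then the sequence is bounded by $b$ plus the size of its first term. The slots and windows considered below are those contained in $[0,t_1]$. The last incomplete one is always covered by the stated bounds on derivatives.

\medskip\noindent(a) \emph{Averaging.} By \eqref{eq:boot}, $p_I=O_\delta(1)$. Since $\nu'$ does not vanish,
\begin{equation}\label{eq:Y}
Y_I=Y_*+O_\delta(\sqrt\eps).
\end{equation}
By \eqref{eq:shape}, the coordinates of $w_I$ obey the equations of Proposition~\ref{prop:triple}(i) up to errors $O(\eps)$. So on a window, $w_I$ is within $O_\delta(\sqrt\eps)$ of a periodic solution of \eqref{eq:three} with $Y=Y_*$. Moreover, $L_I$, $\theta_I$ and $T_I$ vary by $O_\delta(\sqrt\eps)$ there. The integral of a periodic function over a window differs from $\Theta$ times its mean by $O(1)=O(\Theta\delta^2)$. Proposition~\ref{prop:triple}(ii) therefore gives, for $I\ne\emptyset$,
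\begin{equation}\label{eq:window}
\int_{\rm window}T_IQ_I\,ds=\Theta\big(qL_I|T_I|e^{i\chi_I}+O(\delta^2)\big),
\end{equation}
with the right side evaluated at the start of the window.

Now sum \eqref{eq:window} over the windows in one slot of the parent, and write $s'=\eps s$ for the parent's time. On this slot $L_I$ and $T_I$ vary by $O(\tau)$. Outside the short transition, $|e^{i\chi_I}-e^{i\chi_I^*}|\le\eps^{1/4}$. Hence
\begin{equation}\label{eq:slot}
\int_{\rm slot}T_IQ_I\,ds'=\tau\big(qL_I|T_I|e^{i\chi_I^*}+O(\delta^2)\big),
\end{equation}
with the right side evaluated at the start of the slot. By the definition of $Q_J$, this also holds for $|I|=N$, with $e^{i\chi_I^*}=c_I$.

\medskip\noindent(b) \emph{Control of the size.} Let $1\le|I|=n<N$. By \eqref{eq:M},
\begin{equation}\label{eq:h}
\frac{dh_I}{ds}=-\frac{\sigma\eps}{M_I}\im(T_IQ_I)+O(\eps^{3/2}).
\end{equation}
By \eqref{eq:slot}, the increment of $h_I$ over a slot of the parent is therefore
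\[
-\sigma\tau\big(q|T_I|\,b_I\sin\delta+O(\delta^2)\big).
\]
On the other hand, \eqref{eq:dEn} and $|F'|\le\eps\le A$ give $dd_n/ds'=O(\eps)$. So the increment of $h_I-d_n$ has sign $-b_I$. Since $d(h_I-d_n)/ds'=O(1)$, we obtain
\begin{equation}\label{eq:hd}
|h_I-d_n|\le C\tau=C\delta^2<\delta .
\end{equation}

\medskip\noindent(c) \emph{Control of $\tilde H_I$.} Let $|I|<N$. Use \eqref{eq:shape} and $dH(X_{V_I})=-dV_I(X_H)$. The term containing $T_I$ cancels against the derivative of the correction in $\tilde H_I$, up to $O(\eps^2)$. Thus
\[
\frac{d\tilde H_I}{ds}=-\frac\eps2\sum_ja_j^2\re\big(Q_{Ij}\dot\cT_j(w_I)\big)+O(\eps^{3/2}).
\]
On a slot of $I$, the ratio $\dot\cT_j/\cT_j$ varies by $O(\tau)$, and $|\cT_j|\re(\dot\cT_j/\cT_j)=D_j$. Apply \eqref{eq:slot} to the children $Ij$, noting that $e^{i\chi^*_{Ij}}=c_{Ij}+O(\delta)$. By (R3), the increment of $\tilde H_I$ over the slot is
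\[
\varsigma_I\,\eps\tau\Big(\frac q2\sum_ja_j^2L_{Ij}|D_j(w_I)|+O(\delta)\Big).
\]
By Proposition~\ref{prop:triple}(iii), $|D_3|$ has mean at least $\kappa$ on the periodic solutions in (a). Summing over the slots of a window, we conclude that for small $\delta$ the increment $\Delta\tilde H_I$ over the window satisfies
\begin{equation}\label{eq:authority}
\varsigma_I\,\Delta\tilde H_I\ge\kappa\,\eps\Theta .
\end{equation}
It is essential that $\kappa$ does not depend on $\delta$.

\medskip\noindent(d) \emph{Control of the phase.} Let $1\le|I|<N$. We have
\begin{equation}\label{eq:chi}
\frac{d\chi_I}{ds}=\sqrt\eps\,p_I+O(\eps),\qquad
\frac{dp_I}{ds}=\frac{\nu'(Y_*)}{\sqrt\eps\,L_I}\,\frac{d}{ds}(\tilde H_I+h_I)+O_\delta(\eps).
\end{equation}
For the second formula we used \eqref{eq:Y} and the fact that $\tilde H_I$, $h_I$ and $M_I$ have derivatives $O(\eps)$. By \eqref{eq:window} and \eqref{eq:h}, the increment of $p_I$ over a window is
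\[
\Delta p_I=\sqrt\eps\,\Theta\big(U-g_I\sin\chi_I+O(\delta^2)\big),\qquad
U=\frac{\nu'(Y_*)\Delta\tilde H_I}{\eps\Theta L_I}.
\]
By (R2) and \eqref{eq:authority}, $U$ has sign opposite to that of $Z_I$ at the start of the window, and $|U|\ge\kappa$.

Next, $\gamma_I''+g_I\sin\gamma_I=O(\delta)$ almost everywhere. During a transition this follows from Lemma~\ref{lem:pend}, since $g_I$ varies by $O(\tau)$ on a slot of the parent. At rest it holds because $|\sin\chi_I^*|\le\delta$. Together with \eqref{eq:boot}, this gives
\[
\Delta\gamma_I'=\sqrt\eps\,\Theta\big(-g_I\sin\chi_I+O(\delta)\big),\qquad
\Delta(\chi_I-\gamma_I)=\sqrt\eps\,\Theta\,O(\eps^{1/4}).
\]
Hence $\Delta Z_I=\sqrt\eps\,\Theta\,(U+O(\delta))$, which has sign opposite to that of $Z_I$. Since $dZ_I/ds=O_\delta(\sqrt\eps)$, we get $Z_I=O_\delta(\sqrt\eps)$ on $[0,t_1]$.

By \eqref{eq:chi}, in slow time the function $\chi_I-\gamma_I$ solves $X'=-X+Z_I+O(\sqrt\eps)$, with $X(0)=0$. So $\chi_I-\gamma_I$ is $O_\delta(\sqrt\eps)$, and then so is $p_I-\gamma_I'$. This improves the first two bounds in \eqref{eq:boot}.

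For $I=\emptyset$ the quantity $M_\emptyset=1+O(\eps)$ is constant. Thus $\Delta p_\emptyset=\sqrt\eps\,\Theta\,(U+O(\delta^2))$, and the same argument gives $p_\emptyset=O_\delta(\sqrt\eps)$.

\medskip\noindent(e) \emph{Admissibility.} By \eqref{eq:Y},
\[
H(w_I)=Y_*-h_I+O_\delta(\sqrt\eps),
\]
while $H(w_I(0))=Y_*$. Subtracting from \eqref{eq:En} its value at $t=0$, we obtain
\[
A\,d_{n+1}=\sum_{|I|=n}A^{-n}m_I^2\,(d_n-h_I)+O_\delta(\sqrt\eps).
\]
The weights $A^{-n}m_I^2$ add up to one. For $n=0$ we have $d_0=-F$ and $h_\emptyset=O(\eps)$, so $|d_1|\le\sigma/8+O(\delta^2)$. For $n\ge1$, \eqref{eq:hd} gives $d_{n+1}=O(\delta^2)$. Using \eqref{eq:hd} once more, we find $|h_I|\le\sigma/8+O(\delta^2)$, and hence $|\log L_I|\le1/2$. Together with \eqref{eq:Y}, this places every $w_I$ in the interior of $\cS$.
\end{proof}

\bigskip\noindent\textit{Step 5.} We let $N\to\infty$. By \eqref{eq:dEn}, each center $z_I$ is Lipschitz in time, uniformly in $N$, and $z_\emptyset=0$. Along a subsequence, all the centers converge locally uniformly in time. From now on $z_I(t)$, $w_I(t)$ and $E_n(t)$ refer to the limits. They satisfy $w_I(t)\in\cS$ for every word $I$, and
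\begin{equation}\label{eq:Elimit}
|E_n(t)-E_n(0)-F(t)|\le A^n\qquad(n\ge1).
\end{equation}

By \eqref{eq:geom}, the measures $\sum_{|I|=n}m_I\delta_{z_I(t)}$ converge weakly as $n\to\infty$, uniformly in $t$, to probability measures $\mu_t$. For the same reason, the point vortex measures $\mu_t^N$ of \eqref{eq:ode} converge weakly to $\mu_t$. The family $\mu_t$ is weakly continuous, has center of mass $0$, and is supported in a fixed disc. The measure $\mu_0$ is supported in the real axis and does not depend on $f$.

Different clusters of the $n$-th generation are at distance at least $\kappa(\eta\eps)^{n/2}$, and each has mass at most $(1-2\eta)^n$. So $\mu_t$ satisfies the growth condition of Proposition~\ref{prop:weak}, with constants depending on $\eps$. In particular $\mu_t$ has no atoms and belongs to $H^{-1}$. The segments joining each $z_I$ to its three children have total length at most
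\[
C\sum_n\Big(\sum_j\sqrt{a_j\eps}\Big)^n<\infty .
\]
Traversing this tree gives a rectifiable curve that contains the support of $\mu_t$.

We next verify \eqref{eq:schochet}. By \eqref{eq:ode},
\[
\frac{d}{dt}\int\varphi\,d\mu_t^N=\iint_{z\ne z'}\mathcal{H}_\varphi\,d\mu^N_t\,d\mu^N_t+\sum_{|J|=N}m_J\nabla\varphi(z_J)\cdot f_J ,
\]
where the last sum is evaluated on the $N$-th approximation. For $|I|=N-1$ we have $\sum_jm_{Ij}f_{Ij}=0$ and $|f_{Ij}|\le C\eps^{2-N}\ell_I$. The last sum is therefore bounded by
\[
C\|\nabla^2\varphi\|_\infty\,\eps^{2-N}\sum_{|I|=N-1}m_I\ell_I^2=C\|\nabla^2\varphi\|_\infty\,\eps A^{N-1},
\]
which tends to zero. The double integral converges, because $\mathcal{H}_\varphi$ is bounded and is continuous off the diagonal, and $\mu_t\otimes\mu_t$ does not charge the diagonal. Dominated convergence in time gives \eqref{eq:schochet}. By Proposition~\ref{prop:weak}, $u$ is a weak solution in $C([0,\infty);L^2_{loc})$.

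It remains to compute the energy. In $E(\mu_t)$, the pairs of points lying in different clusters of the $n$-th generation contribute $E_n(t)+O(\eps A^n)$, as in the proof of \eqref{eq:En}. The pairs whose last common ancestor $K$ has $|K|=k\ge n$ have total mass at most $A^k$. Their distance is comparable to $\ell_K$, and $|\log\ell_K|\le k\log(1/\eta\eps)$. Thus $E_n(t)\to E(\mu_t)$ as $n\to\infty$, and \eqref{eq:Elimit} yields
\[
E(\mu_t)-E(\mu_0)=F(t).
\]
By \eqref{eq:kinetic}, this is the required identity.
\end{proof}

\section{\label{sec:concl}Conclusions}

The sign condition in Delort's theorem makes the nonlinear term of the Euler equations weakly continuous. We have shown that it places no such constraint on the energy. A single nonnegative initial vorticity, concentrated on a segment, has weak evolutions that lose or gain energy according to any prescribed small Lipschitz law. The energy is exchanged with infinitely small scales, although the vorticity never concentrates at a point and never leaves a rectifiable curve.

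For this initial vorticity the Euler-$\alpha$ solution is unique \cite{OS}. It conserves a filtered energy that does not exceed the initial energy, so by lower semicontinuity its limits as $\alpha\to0$ cannot gain energy. The solutions of Theorem~\ref{thm:main} for which $f$ takes positive values are therefore not such limits. The $\alpha$-regularization thus reaches only part of Delort's class.

Two questions remain open. Our approximations are forced at the smallest scale, and we have not shown that the dissipative solutions are limits of unforced Euler, Euler-$\alpha$ or Navier--Stokes flows. Also, our initial circulation is singular with respect to arc length. We do not know whether a sheet with an integrable nonnegative density can lose energy.

\end{document}
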